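\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{property}{Property}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\arcsinh}{\operatorname{arcsinh}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{The asymptotic growth of Bers' constants for punctured spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Bers' constants for hyperbolic spheres with $n$ cusps are asymptotic to $\beta\sqrt n$, for a constant $\beta$ with $3.16<\beta<3.94$, and that they never exceed $\pi\sqrt{2(n-2)}$. The last bound comes from an inequality with an optimal constant: any Riemannian sphere with marked points has a pants decomposition whose curves have length at most $\sqrt{\pi\cdot\area}$, up to an arbitrarily small error.
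\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic sphere with $n\geq4$ cusps can be cut into pairs of pants along $n-3$ disjoint simple closed geodesics, and in infinitely many ways. By a theorem of Bers \cite{bers}, this can always be done with geodesics whose lengths are bounded in terms of $n$ alone. The best such bound is Bers' constant $\BB_{0,n}$.

Buser \cite{buser} conjectured that Bers' constants grow like the square root of the area. For punctured spheres this was established by Balacheff and Parlier \cite{bp}, whose main theorem reads
\begin{equation}\label{eq:bp}
\BB_{0,n}\leq 30\sqrt{2\pi(n-2)}\approx 75.2\sqrt{n-2}.
\end{equation}
Their proof is an induction based on Besicovitch's lemma. A square root bound with a much larger constant, valid for Riemannian spheres, is derived in \cite{bps} from the diastolic inequality of \cite{bs}. For small $n$, Parlier's linear bound $2\pi(n-2)$ \cite{pa1} is better than \eqref{eq:bp}; see \cite{pa2} for a recent account of the subject. In the other direction, the hairy spheres of \cite{bp} need curves of length about $2.49\sqrt n$ (see the remark at the end of section \ref{sec:ex}). So the order of growth is known, but the bounds are a factor $30$ apart, and they do not tell whether $\BB_{0,n}/\sqrt n$ converges.

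The main goal of this article is to show that it does, and to locate the limit (theorems \ref{th:upper}, \ref{th:limit} and \ref{th:lower}):
$$
\BB_{0,n}\sim\beta\sqrt n\qquad\text{with}\qquad 3.16<\beta<3.94 .
$$
We also replace \eqref{eq:bp}, for every $n\geq 4$, by
$$
\BB_{0,n}\leq\sqrt{\pi}\,\sqrt{2\pi(n-2)} .
$$
Here $2\pi(n-2)$ is the area. The same inequality holds for every Riemannian sphere with marked points, and in that generality the constant $\sqrt\pi$ is optimal (theorem \ref{th:riem}). We do not determine the exact value of $\beta$, and we do not treat surfaces of positive genus.

All the proofs go through an obstruction to short pants decompositions, namely a coherent choice of an inside for every short closed curve. This is a continuous variant of the tangles of Robertson and Seymour \cite{rs}. That it is the only obstruction follows from work of Seymour and Thomas \cite{st}. Related objects were used for planar separators in \cite{ast,ft}, and they are close to the antipodal maps studied by Berger and Croke (see \cite[Section 6]{ck}). We bound the order of a tangle by following it along the Ricci flow. The idea of following a min-max quantity along this flow is borrowed from dimension three \cite{cm,mn}, and the trigonometric test fields we use go back to Berger and Green \cite{green}. To prove convergence we imitate a nearly extremal surface with many more cusps, using the blow-up method of the calculus of variations \cite{fm}.

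The article is organized as follows. Section \ref{sec:prelim} introduces tangles, and section \ref{sec:lemmas} relates them to distances and to pants decompositions. Riemannian spheres are treated in section \ref{sec:riem}. In section \ref{sec:cusps} we prove the upper bounds for punctured spheres and the existence of $\beta$. The lower bound is in section \ref{sec:ex}.

\section{Notations and Preliminaries}\label{sec:prelim}

Throughout, $S$ is the two-sphere and $g_*$ is its round metric of curvature $1$. A {\it metric} is a continuous Riemannian metric on $S$. The length of a pants decomposition is the length of its longest curve. For a metric $g$ and a finite set $P\subset S$ with at least four points, $\BB(g,P)$ is the infimum of the lengths of the pants decompositions of $S\setminus P$. For a hyperbolic sphere $X$ with cusps, $\BB(X)$ is the length of a shortest pants decomposition, and $\BB_{0,n}$ is the supremum of $\BB(X)$ over those $X$ with $n$ cusps. The sequence $\BB_{0,n}$ is increasing \cite[Property 3]{bp}.

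Curves are rectifiable and are taken up to reparametrization; closed curves have no base point and no orientation. Curves converge if suitable parametrizations converge uniformly. This topology is metrizable, length is lower semicontinuous, and the curves of length at most $L$ form a compact set. The reverse of a path $c$ is denoted $\bar c$.

A {\it side} of a closed curve $\gamma$ is a function $\chi:S\setminus\gamma\to\Z_2$ such that, for $p\neq q$, the sum $\chi(p)+\chi(q)$ is the class of $\gamma$ in $H_1(S\setminus\{p,q\};\Z_2)=\Z_2$. Each closed curve has two sides, which differ by the constant $1$. For a simple curve they are the indicator functions of the two discs it bounds, and we identify them with these discs. Sides form a double cover of the space of closed curves: a choice of sides is continuous if its value at any fixed point is locally constant among the curves that avoid this point.

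A {\it triple} consists of three paths $c_1,c_2,c_3$ with the same initial point and the same final point. If sides are chosen for the three closed curves $c_i\bar c_j$, their sum is constant. We call it the {\it defect} of the triple. For a continuous choice of sides, the defect is locally constant.

\begin{definition}
A {\it tangle of order $r$} for a metric $g$ is a continuous choice of a side $\chi_\gamma$ for every closed curve $\gamma$ of length $<2r$, such that every triple of paths of length $<r$ has defect $0$. The {\it width} $w(g)$ is the supremum of the orders of tangles.
\end{definition}

The triple $(c,c,c)$ shows that $\chi_{c\bar c}=0$. In particular the side of a constant curve is $0$, and the side of a very short curve vanishes away from that curve.

\begin{property}\label{prop:basic}
The width has the following properties.
\begin{enumerate}[a)]
\item If $g'\geq\lambda^2g$ then $w(g')\geq\lambda w(g)$.
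\item $w(g_*)\geq\pi$, and $0<w(g)<\infty$ for all $g$.
\item If $g$ is smooth, it has a tangle of order $w(g)$.
\end{enumerate}
\end{property}

\begin{proof}
Item a) is clear. A closed curve of $g_*$-length $<2\pi$ is disjoint from its antipodal image, which is connected. Choosing the side that vanishes on this image gives a tangle of order $\pi$. Along the family of parallels, a continuous choice of sides that starts with $0$ at one pole ends with $1$ at the other. So $2w(g)$ is at most the length of the longest parallel. This proves b).

For c), let $\chi$ be the pointwise limit along an ultrafilter of tangles $\chi^k$ whose orders tend to $w(g)$. Defects still vanish. Let $\gamma,\gamma'$ have length $<2w(g)$, with $\gamma'$ close to $\gamma$. Straighten them to inscribed geodesic polygons with corresponding vertices, and move one polygon to the other. This homotopy stays near $\gamma$, and its maximal length is $<2w(g)$. All $\chi^k$ with $k$ large are continuous along it, so $\chi$ is continuous at $\gamma$.
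\end{proof}

We shall use the following result of Seymour and Thomas. It combines the duality between carvings and tilts with the existence of bond carvings \cite[Sections 4 and 5]{st}, applied to the dual graph. (They use integer weights; real weights follow by rounding.)

\begin{theorem}\label{th:st}
Let $\Gamma\subset S$ be a $2$-connected graph with positive edge lengths, whose faces all have perimeter $<L$. Then one of the following holds.
\begin{enumerate}[i)]
\item There is a tree with vertices of valency $1$ or $3$, whose leaves are the faces of $\Gamma$, such that each of its edges splits the faces into two discs with common boundary of length $<L$.
\item Some sets of faces can be called {\rm small} in such a way that every face is small, no three small sets cover $S$, and whenever $\ell(\partial Y)<L$ exactly one of $Y$ and its complement is small.
\end{enumerate}
\end{theorem}

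\section{Main lemmas}\label{sec:lemmas}

The first lemma says that the width only depends on distances, and that it ignores what happens inside the chosen side of a very short curve.

\begin{lemma}\label{lem:compare}
Let $g,g'$ be metrics with distances $d,d'$, and let $\chi$ be a tangle of order $r>2\delta$ for $g$. Let $C_1,\dots,C_k$ $(k\geq0)$ be piecewise smooth closed discs with disjoint interiors. Suppose that each $\partial C_i$ has $g$-length at most $\delta$ and that $\chi_{\partial C_i}=C_i$. Let $\Gamma$ be the complement of the interiors of the discs. If $d'\geq d-\delta$ on $\Gamma\times\Gamma$, then $w(g')\geq r-2\delta$.
\end{lemma}

\begin{proof}
We first choose sides for the closed curves $\gamma$, of any length, that lie in an open $g$-ball $B=B(x,r)$. Cut $\gamma$ into consecutive arcs $\gamma_j$, and join $x$ to the initial point of $\gamma_j$ by a path $\sigma_j$ with $\ell(\sigma_j\gamma_j)<r$. Set
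$$
\chi^x_\gamma=\sum_j\chi_{\sigma_j\gamma_j\bar\sigma_{j+1}}.
$$
Subdividing an arc, and extending $\sigma_j$ along it, adds a term $\chi_{c\bar c}=0$. Replacing $\sigma_j$ by $\sigma_j'$ changes two terms, each by $\chi_{\sigma_j\bar\sigma_j'}$, because defects vanish and a backtrack can be retracted continuously. So $\chi^x_\gamma$ is well defined. It has three properties.
\begin{enumerate}[a)]
\item It is additive under concatenation, and all triples in $B$ have defect $0$. Indeed the terms of an arc that is used twice cancel.
\item If $x\in\gamma$ and $\ell(\gamma)<2r$, then $\chi^x_\gamma=\chi_\gamma$. To see this, take the $\sigma_j$ along $\gamma$.
\item It is continuous in $x$ and in $\gamma$. Moving $x$ only adds a backtrack to each term. If $\gamma'$ is close to $\gamma$, then $\chi^x_\gamma+\chi^x_{\gamma'}$ is a sum of sides $\chi^x$ of closed curves of small diameter. For such a curve the $\sigma_j$ can be taken equal except near their ends. Each term is then the side of a very short curve, and it vanishes away from that curve.
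\end{enumerate}
Thus for each point $p$, the map $\gamma\mapsto\chi^x_\gamma(p)$ is a class $u_p\in H^1(B\setminus\{p\};\Z_2)$.

Now let $E$ be a compact connected set of $d'$-diameter $<r-2\delta$. Let $E_0$ be the union of $E\cap\Gamma$ and of the boundaries of the discs that meet $E$. It is connected and has $d$-diameter $<r$. Take $x\in E_0$, so that $E_0\subset B$. By b) and c), we have $\chi^x_{\partial C_i}=C_i$ for the discs that meet $E$. Let $U$ be the union of these discs with $\Gamma\cap B$. For $p$ on none of the $\partial C_i$, the restriction of $u_p$ to $(\Gamma\cap B)\setminus\{p\}$ therefore extends uniquely to $U\setminus\{p\}$. The values $u_p(\gamma)$ define a side of each closed curve $\gamma\subset U$. This need only be checked on curves in $\Gamma\cap B$ and on small circles around the two points being compared, where it is clear.

We have chosen sides for the closed curves in $E$, continuously and with all defects $0$. By c) they do not depend on $x\in E_0$, so they do not change when $E$ is enlarged. A closed curve of $g'$-length $<2(r-2\delta)$ has a neighborhood that can serve as $E$. So does a triple of paths of $g'$-length $<r-2\delta$. This gives a tangle of order $r-2\delta$ for $g'$.
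\end{proof}

The second lemma produces a tangle when there is no short pants decomposition.

\begin{lemma}\label{lem:dual}
For every metric $g$ and every $P$, we have $\BB(g,P)\leq2w(g)$.
\end{lemma}

\begin{proof}
Let $2r<L<\BB(g,P)$. We construct a tangle of order $r$. In this proof, lengths are measured with $g$, while diameters, neighborhoods and convexity refer to $g_*$.

Fix $\eps>0$ with $(1+\eps)2r<L$. Choose $\rho>0$ so small that:
\begin{itemize}
\item an arc of great circle of diameter $\leq10\rho$ has length at most $1+\eps$ times the $g$-distance between its ends;
\item a convex polygon of diameter $\leq10\rho$ has perimeter $<L$;
\item the $10\rho$-neighborhoods of three curves of length $\leq L$ never cover $S$.
\end{itemize}
Choose $N$ such that every curve of length $\leq L$ can be cut into $N$ arcs of diameter $<\rho$. Finally let $V$ be a generic finite $\eta$-dense set, with $\eta$ very small in terms of all these data. Let $\Gamma$ be the union of the great circles through two points of $V$. Its faces are convex, have diameter $<\rho$, and contain the points of $P$ in their interiors, at most one each.

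Apply theorem \ref{th:st}. In case i), the boundaries of the discs can be perturbed into disjoint simple curves of length $<L$. They cut $S$ into pairs of pants without marked points and discs with at most one marked point. They thus contain a pants decomposition of $S\setminus P$, which contradicts $L<\BB(g,P)$.

So we are in case ii). Every mod $2$ cycle of $\Gamma$ of length $<L$ has a small side. As no three small sets cover $S$, we have:
\begin{itemize}
\item[$(*)$] if three such cycles sum to zero, so do their small sides.
\end{itemize}
A convex union of faces of diameter $\leq10\rho$ is small. Indeed, either it is a face, or a great circle of $\Gamma$ splits it into two smaller ones and we use $(*)$ and induction.

Given $\gamma$ with $\ell(\gamma)<2r$, cut it into at most $2N$ arcs of diameter $<\rho$. Move each cut point by less than $\eta$ to a point of $V$, and join consecutive points by arcs of great circles. The resulting polygon has length $<L$, and this would remain true with $5N$ arcs. Let $\chi_\gamma$ be the side of $\gamma$ that agrees with the small side of the polygon outside the $5\rho$-neighborhood of $\gamma$. One passes between any two such polygons by adding and deleting vertices, using at most $5N$ at a time. Each step adds a triangle of diameter $\leq 10\rho$, so $\chi_\gamma$ is well defined by $(*)$. It is continuous because nearby curves can use the same polygon. For a triple, cut each path into $N$ arcs; then $(*)$ shows that the defect is $0$.
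\end{proof}

For hyperbolic spheres the width and Bers' constant are essentially the same thing. If $X=S\setminus P$ has the complete hyperbolic metric $g_X$, we take $g_*$ in its conformal class and set $g_{X,M}=\min\{g_X,M^2g_*\}$. This is a metric on $S$. For large $M$ it differs from $g_X$ only far out in the cusps.

\begin{lemma}\label{lem:hyp}
For all large $M$, we have $\BB(X)\leq2w(g_{X,M})\leq\BB(X)+2\log3$.
\end{lemma}

\begin{proof}
Suppose the two metrics agree outside the horodiscs of perimeter $1/2$. Consider an arc of a simple curve which crosses a horodisc of perimeter $1$ and enters the smaller horodisc. It has length at least $2\log2>1$. Being simple, it is homotopic to an arc of the horocycle of length at most $1$. Replacing all such arcs gives $\BB(X)\leq\BB(g_{X,M},P)$, and the first inequality follows from lemma \ref{lem:dual}.

Now suppose there is a tangle of order $r>\BB(X)/2+\log3$. Cut $S$ along a shortest pants decomposition of $X$ and along tiny horocycles. The pieces form a tree, and we direct each edge away from the chosen side of its curve. This tree has a sink. The sink is not a tiny horodisc, since such a disc is the chosen side of its boundary. So there is a pair of pants whose three complementary discs are the chosen sides.

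This pair of pants is the double of a right-angled hexagon, possibly with ideal vertices. Its three seams are at mutual distance at most $\BB(X)/2$. Their closed $\BB(X)/4$-neighborhoods in the hexagon are convex and meet pairwise. Pick a point in each pairwise intersection, and let $x$ be the incenter of the resulting triangle. A hyperbolic triangle has inradius at most $\frac12\log3$, so $x$ is within $\BB(X)/4+\frac12\log3$ of each seam. Doubling gives a triple of paths of length $<r$ from $x$ to its mirror image. Its closed curves are homotopic in $X$ to the three boundary curves, through curves of length $<2r$. A point of $P$ lies in exactly one of the three discs. Evaluating there shows that the defect is $1$, a contradiction.
\end{proof}

\section{Bers' constants for Riemannian spheres}\label{sec:riem}

In this section we prove the following inequality.

\begin{theorem}\label{th:riem}
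For every metric $g$ on $S$ and every set $P$ of marked points,
$$
\BB(g,P)\leq2w(g)\leq\sqrt{\pi\area(g)}.
$$
The constant $\sqrt\pi$ in the bound on $\BB(g,P)$ cannot be lowered.
\end{theorem}

In the next three lemmas $g$ is smooth, with curvature $K$. An {\it isometric circle} is a closed curve of length $2r$ all of whose arcs of length $r$ are minimizing.

\begin{lemma}\label{lem:iso}
An isometric circle $\gamma$ satisfies $\int_\gamma K\leq2\pi^2/r$.
\end{lemma}

\begin{proof}
On an arc of length $r$, the second variation formula with the test function $\sin(\pi s/r)$ gives $\int K\sin^2(\pi s/r)\,ds\leq\pi^2/2r$. Add these inequalities for four arcs whose initial points are $r/2$ apart.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $\chi$ be a tangle of order $r$. Let $\gamma$ be a limit of closed curves of length $<2r$ which is not an isometric circle. Then $\chi$ has a limit at $\gamma$.
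\end{lemma}

\begin{proof}
We may suppose $\ell(\gamma)=2r$. There are two points that cut $\gamma$ into halves $c_1,c_2$ of length $r$ and are joined by a path $c_3$ of length $<r$. If $\gamma_k\to\gamma$ and $\ell(\gamma_k)<2r$, the lengths converge. So we can cut $\gamma_k$ into equal halves $c_1^k\to c_1$ and $c_2^k\to c_2$, and join their ends by $c_3^k\to c_3$ of length $<r$. Then
$$
\chi_{\gamma_k}=\chi_{c_1^k\bar c_3^k}+\chi_{c_2^k\bar c_3^k}.
$$
The right-hand side converges, because $c_1\bar c_3$ and $c_2\bar c_3$ have length $<2r$.
\end{proof}

Consider a triple $(e_1,e_2,e_3)$ of broken geodesics of length at most $r$. We say that it is {\it balanced} by weights $m_i\geq0$, with $\sum m_i=1$, if each $e_i$ with $m_i>0$ is a unit speed geodesic of length $r$ and
$$
\textstyle\sum m_ie_i'(0)=0,\qquad\sum m_ie_i'(r)=0.
$$

\begin{lemma}\label{lem:theta}
If a balanced triple satisfies $\sum m_i\int_{e_i}K>\pi^2/r$, then it is a limit of triples of paths of length $<r$, and none of its closed curves is an isometric circle.
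\end{lemma}

\begin{proof}
If two paths coincide we deform them together and add their weights. So we may suppose that the (two or three) paths are distinct. Consider the first variations $d\ell_i$ of those of length exactly $r$, under deformations that keep the endpoints common. A linear relation between them can only involve geodesics, and it gives a relation between their initial vectors. These are distinct unit vectors of a plane. Hence $\sum m_id\ell_i=0$ is the only relation, up to a factor. In particular, if $e_1\bar e_2$ were an isometric circle then $m_1=m_2=1/2$, contrary to lemma \ref{lem:iso}.

Now restrict attention to the paths of positive weight. The weights determine the angles between them, at both ends. So there is a linear isometry $A$ with $Ae_i'(0)=e_i'(r)$ for all of them. Let $\phi=1$ if $A$ preserves orientation, and $\phi(s)=\cos(\pi s/r)$ otherwise. Let $N_i$ be the positive unit normal of $e_i$. For a vector $v$ at the initial point, the fields
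$$
V_i=\langle v,e_i'(0)\rangle\,e_i'+\langle v,N_i(0)\rangle\,\phi\,N_i
$$
all start at $v$ and end at $Av$, so they define a deformation of the triple. Each of these paths has first variation $0$. The boundary terms of the second variation of $\sum m_i\ell_i$ cancel by the balancing condition. Summing over $v$ in an orthonormal basis, the second variations add up to
$$
\sum m_i\int_{e_i}(\phi'^2-K\phi^2).
$$
If $\phi=1$ this is negative. Otherwise, add the second variation of the deformation $\sin(\pi s/r)N_i$, which fixes the endpoints. The total is then $\pi^2/r-\sum m_i\int_{e_i}K<0$. In both cases one of our deformations has negative weighted second variation.

Extend it to the path of weight $0$, if there is one. After a change of sign, this path has first variation $\leq0$ if its length is $r$. The $d\ell_i$ satisfy only one relation, so we can choose the acceleration of the deformation to make the second variations of all paths of length $r$ equal to their weighted mean. All three lengths then become $<r$.
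\end{proof}

\begin{proof}[Proof of theorem \ref{th:riem}]
The first inequality is lemma \ref{lem:dual}. For the second, property \ref{prop:basic} a) allows us to suppose that $g$ is smooth. Let $g_t$ be the Ricci flow $\partial_tg_t=-2Kg_t$ starting at $g$. By Hamilton \cite{ham} and Chow \cite{chow}, it exists up to the time $T=\area(g)/8\pi$, and $g_t/(T-t)$ converges to a round metric. So $w(g_t)$ is continuous and tends to $0$ as $t\to T$. Fix $C>2\pi^2$. We shall show that
\begin{equation}\label{eq:dini}
w(g_t)^2\geq w(g_0)^2-Ct\qquad\text{for all small }t>0.
\end{equation}
Applied at every initial time, this shows that $w(g_t)^2+Ct$ is nondecreasing. Hence $w(g)^2\leq2\pi^2T=\pi\area(g)/4$, as required.

Let $\chi$ be a tangle of order $r=w(g_0)$ for $g_0$. Put $r_t=\sqrt{r^2-Ct}$, and write $\ell_t$ for $g_t$-length. Let $\mathcal R$ be the set of curves $\gamma$ as in lemma \ref{lem:limit}; it contains all curves with $\ell_0<2r$. Then $\chi$ extends continuously to $\mathcal R$. A section of a covering over a subset of a metric space extends to a neighborhood, so $\chi$ extends continuously to an open set $\OO\supset\mathcal R$. We show that for small $t$ this extension gives a tangle of order $r_t$ for $g_t$.

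\medskip
\noindent{\it Closed curves.} We claim that, for small $t$, all closed curves with $\ell_t<2r_t$ lie in $\OO$. Otherwise there are $t_k\to0$ and $\gamma_k\notin\OO$ with $\ell_{t_k}(\gamma_k)<2r_{t_k}$, converging to some $\gamma\notin\OO$. All these curves have $\ell_0\geq2r$, so $\ell_0(\gamma_k)\to\ell_0(\gamma)=2r$. Therefore $\int_{\gamma_k}K\to\int_\gamma K$. Since
$$
\ell_t=\ell_0-t\int K+O(t^2)\qquad\text{and}\qquad2r_t=2r-Ct/r+O(t^2),
$$
we get $\int_\gamma K\geq C/r>2\pi^2/r$. By lemma \ref{lem:iso}, $\gamma$ is not an isometric circle. It is also a limit of shorter curves: this is clear if it is not a closed geodesic, and otherwise we push it along its unit normal. So $\gamma\in\mathcal R$, a contradiction.

\medskip
\noindent{\it Triples.} Suppose there are $t_k\to0$ and triples of defect $1$ whose paths have $\ell_{t_k}<r_{t_k}$. Fix a large $N$, cut each path into $N$ arcs of equal $g_{t_k}$-length, and straighten the arcs to $g_{t_k}$-geodesics. This can be done without increasing lengths, so the defect is unchanged. The vertices $p^i_j$ of the three paths form a point $\tau_k$ of a finite dimensional manifold, and we may suppose $\tau_k\to\tau$. Near $(\tau,0)$ the functions
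$$
F_i(\cdot,t)=N\sum_jd_{g_t}(p^i_j,p^i_{j+1})^2-r_t^2
$$
are smooth. We have $F_i(\tau_k,t_k)<0$, and $F_i<0$ implies that the $i$-th broken $g_t$-geodesic has $\ell_t<r_t$. Let $I$ be the set of $i$ with $F_i(\tau,0)=0$. By Farkas' lemma there are two cases, where derivatives are taken at $(\tau,0)$.

In the first case, there is a vector $V$ with $d_\tau F_i(V)<\partial_tF_i$ for all $i\in I$. Working in a chart, and for large $k$, all $F_i$ stay negative along $(\tau_k+sV,\,t_k-s)$ for $0\leq s\leq t_k$. The closed curves stay in $\OO$ by the claim, so the defect is constant. At $s=t_k$ it is $0$ because $\chi$ is a tangle for $g_0$. This is a contradiction.

In the second case, there are weights $m_i\geq0$, supported on $I$ and of sum $1$, with $\sum m_id_\tau F_i=0$ and $\sum m_i\partial_tF_i\leq0$. The first condition says that the limit triple $(e_1,e_2,e_3)$ is balanced. For $m_i>0$ we have $\partial_tF_i=C-2r\int_{e_i}K$. So the second condition gives $\sum m_i\int_{e_i}K\geq C/2r>\pi^2/r$. By lemma \ref{lem:theta}, the closed curves of the limit triple lie in $\mathcal R$, and its defect is $0$. The same is then true of the defect of all nearby triples. This is again a contradiction, and \eqref{eq:dini} is proved.

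\medskip
\noindent{\it Optimality.} Let $P$ be $\delta$-dense for $g_*$, and consider a pants decomposition of length $L<2\pi$. Each of its curves lies in a round cap of radius $L/4$, and so does one of the discs it bounds. Directing the dual tree away from these discs, we find a pair of pants whose three complementary components (discs or points of $P$) lie in such caps. Three caps of radius $L/4+\delta$ then cover $S$, which forces $L/4+\delta\geq\pi/2$. So $\BB(g_*,P)\geq2\pi-4\delta$, while $\sqrt{\pi\area(g_*)}=2\pi$.
\end{proof}

\section{Bers' constants for punctured spheres}\label{sec:cusps}

We begin with the upper bounds.

\begin{theorem}\label{th:upper}
For $n\geq4$,
$$
\BB_{0,n}\leq\pi\sqrt{2(n-2)}\qquad\text{and}\qquad\BB_{0,n}\leq\sqrt{(2\pi^2-2\pi+2)\,n}+8<3.932\sqrt n+8.
$$
\end{theorem}

\begin{proof}
The first bound follows from lemma \ref{lem:hyp} and theorem \ref{th:riem}, as $g_{X,M}$ has area at most $2\pi(n-2)$.

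For the second, suppose $\BB(X)>8$ and take a tangle for $g_{X,M}$ of order $r$, with $4<r<\BB(X)/2$. The $n$ horodiscs of perimeter $2$ are embedded and disjoint \cite[Theorem 4.4.6]{buser}, and each has area $2$. Each is the chosen side of its boundary, since the boundary shrinks to the cusp through shorter curves. Replace each of them by a round hemisphere of perimeter $2$, which has area $2/\pi$, and call the new metric $g'$. Distances between points outside the horodiscs do not decrease. Lemma \ref{lem:compare} and theorem \ref{th:riem} give
$$
2(r-4)\leq2w(g')\leq\sqrt{\pi\,(2\pi-2+2/\pi)\,n}.\qedhere
$$
\end{proof}

To go further we view $S$ as $\C\cup\{\infty\}$. For a closed countable set $P$ with at least three points, let $\rho_P|dz|$ be the hyperbolic metric of its complement. The Schwarz lemma has the following two consequences.
\begin{enumerate}[(S1)]
\item There is a universal $c_0>0$ such that, if $P$ contains the vertices of a square of side $s$, then $\rho_P\geq c_0/s$ on that square.
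\item Let $U$ be open and $P\cap U\subset P'$. If $z\in U$ is at $\rho_{P'}$-distance at least $R$ from $\partial U$, then $\rho_{P'}(z)\geq\tanh(R/2)\,\rho_P(z)$.
\end{enumerate}
For (S1), compare with the complement of the four vertices. For (S2), restrict the universal covering map of $S\setminus P'$ to the hyperbolic disc of radius $R$ about a lift of $z$; its image avoids $P$. By (S1), a grid of about $b^2/c_0^2$ cusps per unit area forces $\rho_P\geq b$ on the region it covers.

\begin{theorem}\label{th:limit}
The sequence $\BB_{0,n}/\sqrt n$ converges.
\end{theorem}

\begin{proof}
Let $\beta$ be its upper limit. It is finite by theorem \ref{th:upper} and positive by \cite{bp} or section \ref{sec:ex}. Take surfaces $X_n=S\setminus P_n$, with $n$ running through a subsequence, such that $\BB(X_n)/\sqrt n\to\beta$. For one large $n$ and every large integer $m$, we shall build a surface with about $m^2n$ cusps whose Bers' constant is at least about $m\beta\sqrt n$.

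\medskip
\noindent{\it Step 1: the area does not concentrate.} Let $\mu_n$ be the hyperbolic area measure of $X_n$ divided by $n$. By Hersch's lemma \cite{hersch}, after a M\"obius transformation its center of mass in $\R^3$ is the origin. We may suppose that $\mu_n$ converges weakly to a measure $\mu$, which is then not a Dirac mass.

Suppose $\mu$ has an atom. There are arbitrarily small annuli of a fixed modulus around it with arbitrarily small mass. By the length-area inequality, for any $\eps>0$ and large $n$ there is a circle of length at most $\eps\sqrt n$ in $X_n$ with area at least $cn$ on each side, where $c>0$ does not depend on $\eps$. A disc with $k$ cusps and perimeter $\ell$ has area at most $2\pi k+\ell$, so each side has at least $c'n$ cusps. Cut along the corresponding geodesic $\gamma$, and close up each piece by a pair of pants with two cusps. By \cite[Lemma 4]{bp}, a pants decomposition of a hyperbolic sphere can be changed into one containing $\gamma$ at the cost of adding $\ell(\gamma)$ to its length. Therefore
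$$
\BB(X_n)\leq\BB_{0,\lceil(1-c')n\rceil+2}+\eps\sqrt n .
$$
This gives $\beta\leq\beta\sqrt{1-c'}+\eps$, which is false for small $\eps$. So $\mu$ has no atoms. After a rotation of $\C$, it gives no mass to any horizontal or vertical line.

\medskip
\noindent{\it Step 2: finitely many functions record the distances.} Let $g_n=g_{X_n,M_n}/n$ with $M_n$ large, and let $d_n$ be its distance. We write $g_n=\lambda_n^2|dz|^2$, so that $\lambda_n\leq\rho_{P_n}/\sqrt n$. Fix $r<\beta/2$ and $\delta>0$ much smaller than $r$. By lemma \ref{lem:hyp}, $g_n$ has a tangle of order $r$ for large $n$.

Choose $R$ so large that the exterior of $[-R,R]^2$ has mass much smaller than $\delta^2$. Then choose $s$ so small that the same is true of all horizontal and vertical strips of width $3s$. For large $n$, averaging gives a square $[-R_n,R_n]^2$, with $R\leq R_n\leq2R$, of $g_n$-perimeter at most $\delta$. In every other strip of width $s$, averaging also gives a line along which $s\int\lambda_n^2$, taken inside this square, is much smaller than $\delta^2$. These lines cut the square into rectangles. We call {\it cells} these rectangles and the exterior of the square. Each cell has $g_n$-perimeter at most $\delta$, by the Cauchy--Schwarz inequality, and $g_n$-area at most $\delta^2$. The number of cells is at most some $k$ independent of $n$, and a Euclidean disc of radius $s/2$ meets at most five of them. Let $\Gamma_n$ be the union of their boundaries.

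Every cell $C$ is the chosen side of its boundary. Otherwise, shrink $g_n$ outside $C$ to get a metric of area at most $2\delta^2$. Distances between points of $C$ drop by at most $\delta$. Lemma \ref{lem:compare}, applied to the disc complementary to $C$, shows that this metric has width at least $r-2\delta$. This contradicts theorem \ref{th:riem}.

Take points $q_1,\dots,q_k$, with at least one on the boundary of each cell, and modify each function $d_n(q_j,\cdot)$ twice. First truncate it on every cell to the range of its boundary values. Then compose it with the $1$-Lipschitz function that collapses its range on the exterior cell to $0$ and has slope $1$ elsewhere. We obtain a Lipschitz map $f_n:\C\to\R^k$. We use the maximum norm on $\R^k$, and write $|\nabla f_n|$ for the largest of the norms of the gradients of the components. Then:
\begin{enumerate}[a)]
\item $|\nabla f_n|\leq\lambda_n$ almost everywhere, and $f_n=0$ outside $[-2R,2R]^2$;
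\item $f_n$ has oscillation at most $3\delta$ on every disc of radius $s/2$;
\item $\|f_n(x)-f_n(y)\|\geq d_n(x,y)-2\delta$ for $x,y\in\Gamma_n$.
\end{enumerate}
By a), we may suppose that $f_n$ converges in $L^2$ to some $f\in W^{1,2}$. By b), $\|f_n-f\|_\infty\leq7\delta$ for large $n$.

\medskip
\noindent{\it Step 3: squares on which $f$ is almost affine.} Fix $\eps>0$. Below, $O(\delta)$ has an absolute constant, while $O(\eps)$ may depend on $R$. At almost every $z$, the measure $\mu$ has finite density and $f$ is differentiable in the $L^2$ sense \cite[Chapters 1 and 6]{eg}. That is, there is an affine map $A$ such that squares $Q$ of side $t\to0$ centered at $z$ satisfy
$$
\int_Q\|f-A\|^2=o(t^4),\qquad\int_Q|\nabla(f-A)|^2=o(t^2),\qquad\mu(Q)=O(t^2).
$$
Put $b=1+|\nabla A|$, and choose $\tau<1/10$ with $\tau b^2\leq\eps$. Let $u$ be the distance to $\partial Q$. If $t$ is small, then for all large $n$ there is $u_0\in[2\tau t,3\tau t]$ with
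\begin{equation}\label{eq:close}
\|f_n-A\|\leq\tau t\qquad\text{on the curve }Q\cap\{u=u_0\}.
\end{equation}
Indeed, by averaging and a), on one of these curves $\int\|f_n-A\|^2=o(t^3)$ and $\int|\nabla(f_n-A)|^2=O(t)$. These two estimates give $\sup\|f_n-A\|=o(t)$.

Let $\hat Q$ be the concentric square of side $(1+\tau)t$. By Vitali's covering theorem, we can choose finitely many disjoint such squares $\hat Q_i\subset[-3R,3R]^2$, as small as we like, outside which $\int|\nabla f|^2\leq\eps$. Let $\phi_i$ be a cutoff function supported in $\hat Q_i$ and equal to $1$ near $Q_i$, with gradient at most a constant times $1/\tau_it_i$. Mollify $f+\sum\phi_i(A_i-f)$ at a very small scale. The result is a smooth compactly supported map $\tilde f$ with
\begin{equation}\label{eq:tilde}
\tilde f=A_i\ \text{ on }Q_i,\qquad\int_{\C\setminus\bigcup Q_i}|\nabla\tilde f|^2=O(\eps),\qquad\|\tilde f-f\|_\infty=O(\delta).
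\end{equation}
The integral estimate holds because $\hat Q_i\setminus Q_i$ contributes at most a constant times $\tau_ib_i^2t_i^2+o(t_i^2)$. The last estimate follows from b).

\medskip
\noindent{\it Step 4: tiles.} Fix a large $n$ and consider one of the squares $Q=Q_i$. Define $G:Q\to\R^k$ as follows. On $\{u\geq u_0\}$ let $G=f_n$. On $\{u\leq u_0\}$, truncate each component of $f_n$ between the corresponding components of $A\pm\max\{u-\tau t,0\}$. By \eqref{eq:close}, $G$ is continuous, hence Lipschitz, and $G=A$ on $\{u\leq\tau t\}$. Moreover
$$
|\nabla G|\leq\begin{cases}b&\text{on }\{u\leq\tau t\},\\ \max\{b,\lambda_n\}&\text{on }\{\tau t\leq u\leq u_0\},\\ \lambda_n&\text{on }\{u\geq u_0\}.\end{cases}
$$
Let $T$ consist of $P_n\cap Q$ and of a square grid of mesh about $c_0/(b\sqrt n)$ covering $Q\cap\{u\leq3\tau t\}$. Then $|T|\leq|P_n\cap Q|+O(\eps)\,t^2n$. Let $P'$ be any finite set containing $T$. By (S1), $\rho_{P'}\geq b\sqrt n$ on $\{u\leq3\tau t\}$. The set $\{u\geq\tau t\}$ is thus at hyperbolic distance at least $\tau t\sqrt n$ from $\partial Q$. As $n$ is large, (S2) gives $(1+\eps)\rho_{P'}\geq\rho_{P_n}$ there. Altogether,
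\begin{equation}\label{eq:tile}
|\nabla G|\leq(1+\eps)\rho_{P'}/\sqrt n\qquad\text{almost everywhere on }Q.
\end{equation}

\medskip
\noindent{\it Step 5: the new surface.} Let $m$ be large. Divide each $Q_i$ into $m^2$ equal squares. On each of them, with $\psi$ the homothety onto $Q_i$, place the points $\psi^{-1}(T_i)$ and set
$$
F=A_i+\tfrac1m\,(G_i-A_i)\circ\psi .
$$
Outside the $Q_i$ set $F=\tilde f$. In this region, use (S1) on a fine partition into squares to add grids that force the hyperbolic density to be at least $m\sqrt n\,|\nabla\tilde f|$. By \eqref{eq:tilde} this takes $O(\eps)m^2n$ points. The set $P'$ of all these points satisfies $|P'|\leq(1+O(\eps))m^2n$.

The map $F$ is Lipschitz and compactly supported, and $\|F-f_n\|_\infty=O(\delta)$. On each small square $\nabla F=\nabla G_i\circ\psi$. So \eqref{eq:tile} gives
$$
|\nabla F|\leq(1+\eps)\rho_{P'}/(m\sqrt n)\qquad\text{almost everywhere on }\C .
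$$
Let $X'=S\setminus P'$ and $g'=(1+\eps)^2g_{X',M}/(m^2n)$. For large $M$ the map $F$ is $1$-Lipschitz for $g'$. By c), $d'\geq d_n-O(\delta)$ on $\Gamma_n\times\Gamma_n$. Lemma \ref{lem:compare}, applied to the cells, gives $w(g')\geq r-O(\delta)$. By lemma \ref{lem:hyp},
$$
\BB(X')\geq\frac{m\sqrt n}{1+\eps}\,\bigl(2r-O(\delta)\bigr)-2\log3 .
$$
This holds for all large $m$, and $\BB_{0,N}$ increases with $N$. Hence
$$
\liminf_{N\to\infty}\frac{\BB_{0,N}}{\sqrt N}\geq\frac{2r-O(\delta)}{1+O(\eps)}.
$$
Let $\eps\to0$, then $\delta\to0$, and finally $r\to\beta/2$.
\end{proof}

\section{The hexagonal sphere}\label{sec:ex}

We finish with examples. They are round spheres whose cusps are arranged locally like the lattice $\Lambda=\Z+e^{i\pi/3}\Z$. Put $\kappa=1.92$.

\begin{lemma}\label{lem:hex}
There is a constant $c$ such that the hyperbolic distance between any two points $x,y$ of $\C\setminus\Lambda$ is at least $\kappa|x-y|-c$.
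\end{lemma}

\begin{proof}
Project a path to the punctured torus $(\C\setminus\Lambda)/\Lambda$. After discarding initial and final portions inside the cusp, it can be closed up at bounded cost. So it suffices to show that a closed geodesic of this torus with homology class $v\in\Lambda$ has length $\ell\geq\kappa|v|$.

The equilateral triangles of $\Lambda$ are ideal hyperbolic triangles glued by reflections, so they lift to the Farey tessellation. The geodesic crosses them turning $a_1$ times to the left, then $a_2$ times to the right, and so on periodically. If $x_j$ is the continued fraction $[a_j;a_{j+1},\dots]$, then $\ell=2\sum\log x_j$, summed over a period \cite{series}. During the $j$-th run the geodesic turns around one lattice point. The midpoints of the first and last edges of this run are at Euclidean distance $|\sin(\pi a_j/6)|$. Hence $|v|\leq\sum|\sin(\pi a_j/6)|$.

Let $\varphi$ be the golden ratio and $y_j=1/x_{j+1}<1$. Multiplying each $x_j$ by the telescoping factor $(\varphi+y_{j-1})/(\varphi+y_j)$, we get
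$$
\ell=\sum t_j,\qquad t_j=2\log\Bigl[\varphi\Bigl(1+\frac{a_j-1}{\varphi+y_j}\Bigr)\Bigr].
$$
There are four cases.
\begin{itemize}
\item If $a_j=1$, then $t_j>0.96=\kappa/2$.
\item If $a_j\geq3$, then $t_j>2.09=\kappa+0.17$.
\item If $a_j=2$ and $y_j\leq3/4$, then $t_j>1.666>\kappa\sqrt3/2$.
\item If $a_j=2$ and $y_j>3/4$, then $t_j>\log5>\kappa\sqrt3/2-0.06$. In this case $a_{j+1}=1$ and $a_{j+2}\geq3$, so the excess of $t_{j+2}$ makes up the loss.
\end{itemize}
Summing gives $\ell\geq\kappa|v|$.
\end{proof}

\begin{theorem}\label{th:lower}
We have $\displaystyle\liminf_{n\to\infty}\BB_{0,n}/\sqrt n\geq\kappa\sqrt{\pi\sqrt3/2}>3.16$.
\end{theorem}

\begin{proof}
Write $g_*=\sigma^2|dz|^2$, with distance $d_*$, and fix a small $\eps>0$. Take a square whose exterior has $g_*$-area less than $\eps$. Cut it into squares $Q$ of side $t$ so small that $\sum\sigma_Q^2t^2\leq4\pi+\eps$, where $\sigma_Q=\max_Q\sigma$. On each $Q$ let $u$ be the distance to $\partial Q$. Let $W$ be the union of the exterior and of the sets $\{u\leq2\eps t\}$.

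For large $m$, let $P$ consist of the points of the lattice $\Lambda_Q=\Lambda/(m\sigma_Q)$ in each $Q$, together with grids that force $\rho_P\geq\kappa m\sigma$ on $W$. For this we use (S1), in the coordinate $1/z$ on the exterior. Then
$$
|P|\leq\bigl(8\pi/\sqrt3+O(\eps)\bigr)m^2 .
$$
By (S2), $\rho_P\geq(1-\eps)\rho_{\Lambda_Q}$ on $Q\cap\{u\geq\eps t\}$.

Consider a path in $X=S\setminus P$. Each time it reaches $\{u\geq2\eps t\}$, follow it until it returns to $\{u=\eps t\}$ or ends. By lemma \ref{lem:hex}, such an excursion from $z$ to $z'$ has length at least $(1-\eps)(\kappa m\sigma_Q|z-z'|-c)$, and $\sigma_Q|z-z'|\geq d_*(z,z')$. For all excursions but the last, $|z-z'|\geq\eps t$, so the term $c$ is negligible when $m$ is large. The rest of the path lies in $W$. Therefore
$$
d_X\geq(1-\eps)^2\kappa m\,d_*-c .
$$
By Dini's theorem the distance of $g_{X,M}$ satisfies the same inequality for large $M$, with $c+1$ in place of $c$. Now use $w(g_*)\geq\pi$, lemma \ref{lem:compare} with no discs, and lemma \ref{lem:hyp}. They give
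$$
\BB(X)\geq2\pi(1-\eps)^2\kappa m-O(1).
$$
As $\BB_{0,n}$ is increasing, the theorem follows by letting $m\to\infty$ and then $\eps\to0$.
\end{proof}

Theorems \ref{th:upper}, \ref{th:limit} and \ref{th:lower} together show that $\BB_{0,n}\sim\beta\sqrt n$ with $3.16<\beta<3.94$.

\begin{remark}
Corollary 3 of the arXiv version of \cite{bp} states a lower bound with leading term $4\sqrt2\arcsinh(1)\sqrt n\approx4.99\sqrt n$, which is incompatible with theorem \ref{th:upper}. The discrepancy is a factor $2$ in the side $x_0$ of the pentagon used there. In the cusped case the pentagon formula reads $\sinh^2x_0=1$, so $x_0=\arcsinh1$ rather than $2\arcsinh1$. With this value the hairy spheres give $2\sqrt2\arcsinh(1)\sqrt n\approx2.49\sqrt n$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ast} N. Alon, P. Seymour and R. Thomas, Planar separators, {\it SIAM J. Discrete Math.} 7 (1994), 184--193.

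\bibitem{bp} F. Balacheff and H. Parlier, Bers' constants for punctured spheres and hyperelliptic surfaces, {\it J. Topol. Anal.} 4 (2012), 271--296. Statement numbers refer to arXiv:0911.5149.

\bibitem{bps} F. Balacheff, H. Parlier and S. Sabourau, Short loop decompositions of surfaces and the geometry of Jacobians, {\it Geom. Funct. Anal.} 22 (2012), 37--73.

\bibitem{bs} F. Balacheff and S. Sabourau, Diastolic and isoperimetric inequalities on surfaces, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010), 579--605.

\bibitem{bers} L. Bers, An inequality for Riemann surfaces, in {\it Differential geometry and complex analysis}, Springer, 1985, 87--93.

\bibitem{buser} P. Buser, {\it Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{chow} B. Chow, The Ricci flow on the $2$-sphere, {\it J. Differential Geom.} 33 (1991), 325--334.

\bibitem{cm} T. Colding and W. Minicozzi, Estimates for the extinction time for the Ricci flow on certain $3$-manifolds and a question of Perelman, {\it J. Amer. Math. Soc.} 18 (2005), 561--569.

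\bibitem{ck} C. Croke and M. Katz, Universal volume bounds in Riemannian manifolds, {\it Surv. Differ. Geom.} 8 (2003), 109--137.

\bibitem{eg} L. Evans and R. Gariepy, {\it Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem{ft} F. Fomin and D. Thilikos, New upper bounds on the decomposability of planar graphs, {\it J. Graph Theory} 51 (2006), 53--81.

\bibitem{fm} I. Fonseca and S. M\"uller, Quasi-convex integrands and lower semicontinuity in $L^1$, {\it SIAM J. Math. Anal.} 23 (1992), 1081--1098.

\bibitem{green} L. Green, Auf Wiedersehensfl\"achen, {\it Ann. of Math.} 78 (1963), 289--299.

\bibitem{ham} R. Hamilton, The Ricci flow on surfaces, {\it Contemp. Math.} 71 (1988), 237--262.

\bibitem{hersch} J. Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, {\it C. R. Acad. Sci. Paris} 270 (1970), 1645--1648.

\bibitem{mn} F. C. Marques and A. Neves, Rigidity of min-max minimal spheres in three-manifolds, {\it Duke Math. J.} 161 (2012), 2725--2752.

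\bibitem{pa1} H. Parlier, A shorter note on shorter pants, arXiv:2304.06973.

\bibitem{pa2} H. Parlier, The full length of short pants, arXiv:2611.12473.

\bibitem{rs} N. Robertson and P. Seymour, Graph minors X. Obstructions to tree-decomposition, {\it J. Combin. Theory Ser. B} 52 (1991), 153--190.

\bibitem{series} C. Series, The modular surface and continued fractions, {\it J. London Math. Soc.} 31 (1985), 69--80.

\bibitem{st} P. Seymour and R. Thomas, Call routing and the ratcatcher, {\it Combinatorica} 14 (1994), 217--241.

\end{th
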